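\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\Cn}{\mathcal{C}^n}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\UA}{U\!A}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}

\title[Cohomology rings of configuration spaces of surfaces]{The cohomology rings of the unordered configuration spaces of all surfaces of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
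We determine the rational cohomology ring of the space of $n$ unordered points on any connected surface of finite type, for every $n$, and we decide in each case whether this space is formal. For closed orientable surfaces we also find minimal generators of the ring and describe how the mapping class group acts on it.
\end{abstract}
\maketitle

\section*{Introduction}
We compute the cup product in the rational cohomology of the unordered configuration space $\Cn(\Sigma)$, for every $n\ge1$ and every connected surface $\Sigma$ of finite type. Except for the sphere and the projective plane, this is the cohomology ring of the braid group of $\Sigma$.

The additive theory is well developed. After the work of Arnol'd \cite{Arn}, B\"odigheimer and Cohen \cite{BC} and Knudsen \cite{Knu}, the Betti numbers for all surfaces were found by Drummond-Cole and Knudsen \cite{DCK}. For closed orientable surfaces, Pagaria \cite{Pag2} refined them to mixed Hodge numbers and symplectic characters. The action of the mapping class group has been studied by Looijenga \cite{Loo}, Stavrou \cite{Sta}, Bianchi and Stavrou \cite{BS}, and Dupont and Hain \cite{DH}.

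Less is known about products. F\'elix and Tanr\'e \cite{FT} described the multiplication in a cochain model for projective manifolds, and asked for the cohomology algebra in general (their Open Problem 2). Pagaria \cite{Pag} determined the ring for the torus and proved formality in that case. For surfaces with one boundary component the ring is left as a conjecture in \cite{Sta}. We know of no earlier determination of the ring in genus at least two.

We extend the results of \cite{Pag} by giving:
\begin{itemize}
\item the ring for closed orientable surfaces of any genus (Theorem~\ref{thm:main}), with minimal generators (Corollary~\ref{cor:gen}),
\item the ring for open and for non-orientable surfaces (Theorems~\ref{thm:open} and~\ref{thm:nonor}),
\item the list of all pairs $(\Sigma,n)$ such that $\Cn(\Sigma)$ is formal (Theorem~\ref{thm:formal}).
\end{itemize}
For a closed surface of genus $g\geq 1$ the answer has the following shape. Let $(\Omega,\partial)$ be the polynomial de Rham algebra of a symplectic vector space $(\Q^{2g},\omega)$. Then the cohomology ring is the quotient of
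\[
\frac{\{\phi\in\Omega\mid\omega\wedge\partial\phi=0\}}{\omega\wedge\partial\Omega}\otimes\ext(\beta),\qquad \deg\beta=3,
\]
by explicit relations in degrees $n$ and $n+1$ and by everything of higher degree. In contrast with the torus, for $g\ge2$ the degrees of the generators grow with $n$, and formality fails for all $n\ge3$.

Section~\ref{s:model} presents the invariant part of the Kri\v z model as a quotient of a free algebra. Section~\ref{s:rep} decomposes $\Omega$ under the symplectic group. The rings are computed in Sections~\ref{s:ring} and~\ref{s:other}, and formality is decided in Section~\ref{s:formal}. Section~\ref{s:mcg} expresses the action of the mapping class group in our presentation; we claim no priority for the underlying linear representation.

Cohomology has rational coefficients. All algebras are graded commutative, and $B[z]$ denotes the free graded commutative extension of $B$ by $z$.

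\section{The Kri\v z model}\label{s:model}
In the first three sections $X$ is a smooth projective complex curve of genus $g\ge1$, and
\[N=n+g-1.\]
Let $V=H^1(X)$ and let $p\in H^2(X)$ be the class of a point, so that $vv'=\langle v,v'\rangle p$. Fix a symplectic basis $x_1,y_1,\dots,x_g,y_g$ with $\langle x_k,y_k\rangle=1$. We write $h^{(i)}$ for the pullback of $h\in H^\bullet(X)$ along the $i$-th projection of $X^n$.

The Kri\v z model $A$ is generated over $H^\bullet(X^n)$ by elements $G_{ij}=G_{ji}$ of degree one, for $i\neq j$, with
\begin{gather*}
G_{ij}(h^{(i)}-h^{(j)})=0,\qquad G_{ij}G_{jk}+G_{jk}G_{ki}+G_{ki}G_{ij}=0,\\
dG_{ij}=p^{(i)}+p^{(j)}-\sum_k\big(x_k^{(i)}y_k^{(j)}+x_k^{(j)}y_k^{(i)}\big).
\end{gather*}
The factors $G_{ij}$ of a monomial join the indices into \emph{blocks}, and each block carries a \emph{label} in $H^\bullet(X)$. Thus $A$ is a direct sum indexed by the partitions of $\{1,\dots,n\}$. Put $\UA=A^{\Sn}$.

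\begin{thm}[\cite{Kri,Tot}; see also \cite{Dup,CH}]\label{thm:kriz}
The dga $\UA$ is a rational model of $\Cn(X)$. The dga $A$ is the second page of the Leray spectral sequence of the inclusion of the ordered configuration space in $X^n$. The ring isomorphism $H(\UA)\cong H^\bullet(\Cn(X))$ can be chosen to split the Leray filtration, which is the weight filtration up to reindexing.
\end{thm}

\subsection{Polynomial forms}
Let $\Omega=\ext V\otimes SV$. A vector $v\in V$ gives an exterior generator $\bar v$ of degree $1$ and a polynomial generator $v$ of degree $2$. Elements of $\Omega^{i,j}=\ext^iV\otimes S^jV$ are called $i$-forms and have degree $i+2j$. We denote the part of degree $e$ by $\Omega_e$.

Define odd derivations $\partial$ and $\iota$ by $\partial v=\bar v$, $\partial\bar v=0$, $\iota\bar v=v$, $\iota v=0$. A form is \emph{closed} if $\partial$ kills it. Set
\[
\omega=\sum_k\bar x_k\bar y_k,\qquad \lambda=\frac12\sum_k(x_k\bar y_k-y_k\bar x_k),\qquad
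\Lambda=\sum_k\frac{\partial}{\partial\bar y_k}\frac{\partial}{\partial\bar x_k}.
\]
Then $\partial(\lambda)=\omega$, $\iota(\omega)=2\lambda$ and $\iota(\lambda)=0$. As operators on $\Omega^{i,j}$,
\begin{equation}\label{eq:comm}
\partial\iota+\iota\partial=i+j,\qquad[\Lambda,\omega]=g-i,\qquad[\Lambda,\lambda]=-\tfrac12\iota,\qquad[\Lambda,\iota]=0.
\end{equation}

\subsection{The invariant subalgebra}
Let $F=\Omega[s,p,t]$, where $s,p,t$ have degrees $1,2,3$, with differential
\[d\phi=p\,\partial\phi\quad(\phi\in\Omega),\qquad ds=Np-\omega,\qquad dp=0,\qquad dt=p^2.\]
This is a form of the section space model of \cite{FTh}. Define $\pi\colon F\to\UA$ by
\begin{gather*}
\bar v\mapsto\sum_iv^{(i)},\qquad p\mapsto\sum_ip^{(i)},\\
s\mapsto\sum_{i<j}G_{ij},\qquad v\mapsto\frac12\sum_{i\ne j}G_{ij}v^{(i)},\qquad t\mapsto\sum_{i\ne j}G_{ij}p^{(i)}.
\end{gather*}
It commutes with $d$. Indeed $d(G_{ij}v^{(i)})=p^{(i)}v^{(j)}+p^{(j)}v^{(i)}$ and $d(G_{ij}p^{(i)})=p^{(i)}p^{(j)}$, while $\sum_k\sum_{i\ne j}x_k^{(i)}y_k^{(j)}=\pi(\omega-gp)$.

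Give $\bar v,p$ \emph{length} one and $s,v,t$ length two. The monomials of length at most $n$ span a subcomplex $F_{\le n}$. For a monomial $z$, let $\nu(z)$ be the sum of those terms in the expansion of $\pi(z)$ whose indices are all distinct. The linear map $\nu$ kills the monomials of length greater than $n$. By \cite[Theorem 1]{FT}, it maps $F_{\le n}$ bijectively onto $\UA$. The reason is that a term with a block of size at least three has zero symmetrization.

Put $\bar F=F/(p^2,t)$ and $\fa=\nu((p^2,t))$. Let $\Psi$ be the $\Q[p]$-linear automorphism of $\bar F$ given by
\[
\Psi(\phi)=(1+p\Lambda)\phi,\qquad\Psi(s\phi)=(s+2\iota)(1+p\Lambda)\phi\qquad(\phi\in\Omega).
\]
Additive reductions like (1) and (2) below are used in \cite{DCK,Pag2}, and (3) is a form of the product rule of \cite{FT}.

\begin{lemma}\label{lem:wick}
\begin{enumerate}
\item The map $\pi\colon F_{\le n}\to\UA$ is an isomorphism of complexes.
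\item The space $\fa$ is an acyclic differential ideal, and $\pi$ induces a dga map $\bar\pi\colon\bar F\to\UA/\fa$ that is bijective on $\bar F_{\le n}$.
\item We have $\bar\pi=\nu\circ\Psi$ modulo $\fa$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Group the terms of $\pi(z)$ according to which indices coincide. A group with $n'$ distinct indices is the symmetrization of an element of the model for $n'$ points, so it lies in $\nu(F_{\le n'})$. Hence $\nu^{-1}\pi$ is unitriangular on $F_{\le n}$.

(2) The elements $p^{(i)}p^{(j)}$ and $G_{ij}p^{(i)}$ generate a differential ideal of $A$. It is spanned by the monomials that have the label $p$ on two blocks, or on a block of size at least two. Its invariant part is therefore $\fa$, and it contains $\pi(p^2)$ and $\pi(t)$. By (1) and a dimension count, $\pi$ identifies $\fa$ with $(p^2,t)\cap F_{\le n}$. This complex is $p^2K\oplus tK$ with $K=\Omega[s,p]_{\le n-2}$. It is the cone of an isomorphism, so it is acyclic.

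(3) If two factors $G_{ij}$ share an index, the term vanishes or has a block of size at least three. Modulo $\fa$, only two kinds of coincidence remain. Two factors $\bar v,\bar v'$ may share an index and give $\langle v,v'\rangle p$. This can happen only once, and it contributes $p\Lambda$. One factor $\bar v$ may fall on either index of $s$ and give $2v$, which contributes $2\iota$.
\end{proof}

Let $M=\Omega[\beta]$, where $\deg\beta=3$, with differential $D\phi=\frac1N\omega\,\partial\phi$ and $D\beta=0$. Its cohomology ring is $\cH[\beta]$, where
\[\cH=\{\phi\in\Omega\mid\omega\,\partial\phi=0\}\big/\omega\,\partial\Omega\]
does not depend on $n$.

\begin{lemma}\label{lem:rho}
The formulas $\rho(\phi)=\phi-\frac1Ns\,\partial\phi$ and $\rho(\beta)=\lambda+ps-Nt$ define a quasi-isomorphism of dgas $\rho\colon M\to F$. It has a left inverse $\kappa$, equal to the identity on $\Omega$, with
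\[\kappa(s)=0,\qquad\kappa(p)=\omega/N,\qquad\kappa(t)=(\lambda-\beta)/N.\]
The projection $F\to\bar F$ is also a quasi-isomorphism.
\end{lemma}
\begin{proof}
The map $\rho$ is multiplicative because $s^2=0$. The identities $d\rho=\rho D$, $D\kappa=\kappa d$ and $\kappa\rho=\mathrm{id}$ hold on generators. Since $N\ne0$, the elements $\bar v,\rho(v),\rho(\beta),s,ds$ freely generate $F$, so $F\cong M\otimes\Q[s,ds]$. The ideal $(p^2,t)$ is acyclic, as in Lemma~\ref{lem:wick}.
\end{proof}

\section{Representation theory on polynomial forms}\label{s:rep}
A form is \emph{primitive} if $\Lambda$ kills it. For a nonzero primitive $i$-form $\phi$, the Lefschetz decomposition gives
\begin{equation}\label{eq:lef}
\omega^a\phi\ne0\iff a\le g-i,\qquad\Lambda(\omega^a\phi)=a(g-i-a+1)\,\omega^{a-1}\phi.
\end{equation}

\begin{definition}
For $1\le k\le g$ and $l\ge0$, let $W_{k,l}\subset\Omega^{k,l}$ be the $\Sp(V)$-module generated by $x_1^l\bar x_1\cdots\bar x_k$. It is irreducible, with highest weight the hook $(l+1,1^{k-1})$. For $w\in W_{k,l}$ we always write $r=g-k$ and $m=k+l$, and we put
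\[
w_1=\partial(\lambda\,\iota w)=\omega\,\iota w-m\lambda w,\qquad w_2=\omega^r\iota w,\qquad w_3=\omega^r\lambda\,\iota w.
\]
Their degrees exceed $\deg w=k+2l$ by $3$, $2r+1$ and $2r+4$ respectively. We also put $\mu=\omega^{g-1}\lambda$, of degree $2g+1$.
\end{definition}

Each $w$ is closed and primitive. By \eqref{eq:comm}, the forms $\iota w$ and $\lambda\,\iota w$ are primitive, and
\begin{equation}\label{eq:w}
\partial\iota w=mw,\qquad\iota(\omega^aw_1)=(m+2+2a)\,\omega^a\lambda\,\iota w,\qquad\Lambda w_1=(r+1+\tfrac m2)\,\iota w.
\end{equation}
The multiplicities in $\Omega$ are known (compare \cite{Pag2}), but we need explicit embeddings.

\begin{lemma}\label{lem:dec}
The module $\Omega$ is the direct sum of the lines spanned by $\omega^a$ $(0\le a\le g)$ and $\omega^a\lambda$ $(0\le a<g)$, and of the copies of all the $W_{k,l}$ embedded by
\[w\mapsto\omega^aw,\quad\omega^a\iota w,\quad\omega^aw_1,\quad\omega^a\lambda\,\iota w\qquad(0\le a\le r).\]
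\end{lemma}
\begin{proof}
For $w=x_1^l\bar x_1\cdots\bar x_k$, the part of $\lambda\,\iota w$ involving $\bar y_1$ is $\frac12x_1\bar y_1\iota w\neq0$. So the $4(r+1)$ maps are nonzero, by \eqref{eq:lef} and \eqref{eq:w}. Only $\omega^{a+1}\iota w$ and $\omega^aw_1$, with $a<r$, have the same bidegree. The second is closed and the first is not. Hence the sum is direct.

We count multiplicities with the symplectic Pieri rule \cite{Oka}. For partitions $\alpha,\gamma$ with at most $g$ rows, the multiplicity of the irreducible module $V_\gamma$ in $V_\alpha\otimes SV$ is the number of partitions $\zeta$ such that $\alpha/\zeta$ and $\gamma/\zeta$ are horizontal strips. The module $\ext V$ consists of $g-i+1$ copies of $V_{(1^i)}$ for each $0\le i\le g$. If $\alpha=(1^i)$, then $\gamma$ is empty or a hook. A hook with $k$ rows occurs $1,2,1$ times for $i=k-1,k,k+1$. Its total multiplicity is $(r+2)+2(r+1)+r=4(r+1)$. The trivial module occurs once for $i=0$ and once for $i=1$, hence $2g+1$ times in all.
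\end{proof}

\begin{cor}\label{cor:bases}
Let $w$ run through bases of all the $W_{k,l}$.
\begin{enumerate}
\item The elements $1,\omega,\mu,w,w_1,w_2,w_3$ form a basis of $\cH$.
\item The elements $\omega^g,\omega^rw,\omega^{r+1}\iota w$ form a basis of the closed forms killed by $\omega$.
\item The elements $1,\lambda,\iota w,\lambda\,\iota w$ form a basis of $\overline\Omega=\Omega/(\partial\Omega+\omega\Omega)$.
\end{enumerate}
\end{cor}
\begin{proof}
The operator $\partial$ sends $\omega^a\lambda$, $\omega^a\iota w$, $\omega^a\lambda\,\iota w$ to $\omega^{a+1}$, $m\omega^aw$, $\omega^aw_1$, and it kills the other summands. By \eqref{eq:lef}, $\omega^{r+1}$ kills $w$ and $\lambda\,\iota w$, hence also $w_1$. The form $\omega^{r+1}\iota w$ is nonzero and closed, so by its bidegree it is a nonzero multiple of $\omega^rw_1$. All three statements can now be read from Lemma~\ref{lem:dec}.
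\end{proof}

\section{The cohomology ring}\label{s:ring}
For $w\in W_{k,l}$, put $\epsilon=1$ if $r=1$, and $\epsilon=0$ otherwise.

\begin{thm}\label{thm:main}
For all $g,n\ge1$, the map $\pi\rho$ induces a ring isomorphism
\[\cH[\beta]/J_n\cong H^\bullet(\Cn(X)).\]
The ideal $J_n$ is zero in degrees below $n$ and contains everything of degree above $n+1$. In degree $n$ it is spanned by those of the following elements that have degree $n$:
\begin{gather*}
N^2w_2-\epsilon\big((8m+9)w_1-3m\beta w\big),\qquad N(3w_3+\beta w_2)-4\epsilon\beta w_1,\\
9g\mu+(4-g)\beta\omega^{g-1}.
\end{gather*}
In degree $n+1$ it is spanned by those of the following that have degree $n+1$:
\begin{gather*}
w,\qquad3w_1-(2r+m+2)\beta w,\qquad3(m+1)w_2-2\epsilon(m+2)\beta w,\\
N^2w_3+3\epsilon\beta w_1,\qquad N^2\beta w_2-\epsilon(8m+25)\beta w_1,\qquad\beta w_3,\qquad\beta,\qquad\beta\mu,\qquad\mu'.
\end{gather*}
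Here $\mu'=25\mu+3\beta\omega$ if $g=2$, and $\mu'=\mu$ otherwise.
\end{thm}
\begin{proof}
Let $I=\ker\bar\pi$. By Lemma~\ref{lem:wick}, $\bar F=\bar F_{\le n}\oplus I$ as complexes. Together with Lemma~\ref{lem:rho}, this shows that $\cH[\beta]\cong H(\bar F)\to H^\bullet(\Cn(X))$ is onto, with kernel $H(I)$.

The space $\Psi(I)$ is spanned by the monomials of length greater than $n$. On $\Omega$, $s\Omega$, $p\Omega$, $ps\Omega$, length minus degree equals $0,1,-1,0$. So $I$ vanishes below degree $n$ and equals $\bar F$ above degree $n+1$.

\emph{Degree $n$.} The elements of $I$ of degree $n$ are
\[z=\Psi^{-1}(s\phi)=(s-2\iota)(1-p\Lambda)\phi,\qquad\phi\in\Omega_{n-1}.\]
Computing in $F$, we find
\[
dz=-\omega\phi-ps\,\partial\phi+p(N+\omega\Lambda-2\partial\iota)\phi+p^2z',\qquad z'=(s\partial-N+2\partial\iota)\Lambda\phi.
\]
If $z$ is a cocycle of $\bar F$, then $\omega\phi=\partial\phi=0$. Conversely, if $\phi\in\Omega^{i,j}$ satisfies these two equations, then by \eqref{eq:comm} the third term is $(N+i-g-2i-2j)\,p\phi=0$. In that case $z-tz'$ is a cocycle of $F$ lifting $z$. Therefore $J_n$ is spanned in degree $n$ by the classes
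\[
\Theta(\phi)=-N\kappa(z-tz')=2N\iota\phi-2\omega\,\iota\Lambda\phi+(\beta-\lambda)(N-2\partial\iota)\Lambda\phi,
\]
where $\phi$ has degree $n-1$ and is as in Corollary~\ref{cor:bases}(2).

Let $\phi=\omega^rw$. Then $N=2m+3r$ and $\Lambda\phi=r\omega^{r-1}w$, and $N-2\partial\iota$ acts on $\Lambda\phi$ as $4-r$. Using $\iota(\omega^aw)=2a\omega^{a-1}\lambda w+\omega^a\iota w$, we get
\[
\Theta(\phi)=4(m+r)w_2+r(8m+9r)\,\omega^{r-1}\lambda w+r(4-r)\beta\omega^{r-1}w.
\]
The same computation with $w=1$, $m=0$, $r=g$ gives $\Theta(\omega^g)$, which is $g$ times the third relation. For $w\in W_{k,l}$ we substitute $m\lambda w=\omega\,\iota w-w_1$ and obtain
\[
m\Theta(\phi)=N^2w_2-r\omega^{r-1}\big((8m+9r)w_1-m(4-r)\beta w\big).
\]
This is the first relation, because $\omega w$ and $\omega w_1$ vanish in $\cH$.

Let $\phi=\omega^{r+1}\iota w/(r+1)$. Then
\[\iota\phi=2w_3,\qquad\Lambda\phi=w_2,\qquad\omega\,\iota w_2=2rw_3,\qquad\partial\iota w_2=2r\omega^{r-1}w_1.\]
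Since $\lambda w_2=w_3$ and $\lambda w_1=\omega\lambda\,\iota w$, we get $\Theta(\phi)=3Nw_3+N\beta w_2-4r\beta\omega^{r-1}w_1$. This is the second relation.

\emph{Degree $n+1$.} In degrees $n$ and $n+1$, the complex $\bar F_{\le n}$ is
\[\Omega_n\oplus p\Omega_{n-2}\oplus ps\Omega_{n-3}\longrightarrow p\Omega_{n-1},\]
and its cokernel is $p\overline\Omega_{n-1}$. By Lemma~\ref{lem:wick}(3), a cocycle $\psi+\beta\chi\in M$ of degree $n+1$ is sent to the component in $p\Omega$ of $\Psi\rho(\psi+\beta\chi)$. In $\bar F$ we have
\[\rho(\psi+\beta\chi)=\psi+\lambda\chi+\tfrac1Ns(\lambda\,\partial\chi-\partial\psi)+ps\chi.\]
Using \eqref{eq:comm}, we see that $J_n$ is, in degree $n+1$, the kernel of
\[
\tau(\psi+\beta\chi)=\Lambda Q\psi+\lambda\Lambda Q\chi+\tfrac32\iota\chi\in\overline\Omega,\qquad\text{where }Q=1-\tfrac2N\iota\partial.
\]

The map $\tau$ is equivariant and lowers degrees by two. By Corollary~\ref{cor:bases}(3), it kills every copy of $W_{k,l}$ outside degrees $\deg w+3$ and $\deg w+6$, and every invariant outside degrees $2$ and $5$. It remains to evaluate $\tau$ on the other basis elements. In each case $N$ is fixed by the condition that the element has degree $n+1$.

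The operator $Q$ fixes closed forms, so \eqref{eq:w} gives
\begin{gather*}
\tau(\beta w)=\tfrac32\iota w,\qquad\tau(w_1)=(r+1+\tfrac m2)\iota w,\qquad\tau(\omega)=g,\\
\tau(\beta w_1)=(2m+r+4)\lambda\,\iota w=N\lambda\,\iota w,\qquad\tau(\beta\omega)=(g+3)\lambda.
\end{gather*}
If $r=1$, there are three more elements. We have $\Lambda Qw_2=(2-\frac{2m}N)\iota w$, $\iota w_2=2\lambda\,\iota w$ and $\Lambda Qw_3=(1-\frac{2m+8}N)\lambda\,\iota w$. Here $N=2m+2$ for $w_2$, and $N=2m+5$ for $w_3$ and $\beta w_2$. Thus
\[
\tau(w_2)=\frac{m+2}{m+1}\iota w,\qquad\tau(w_3)=-\frac3N\lambda\,\iota w,\qquad\tau(\beta w_2)=\frac{8m+25}N\lambda\,\iota w.
\]
Finally, if $g=2$ then $\mu$ has degree $5$, $N=5$ and $\tau(\mu)=-\frac35\lambda$. The kernel of $\tau$ is therefore spanned by the listed elements.
\end{proof}

The maps $\pi$ and $\rho$ preserve Hodge types if the generators $\bar v$, $v$ and $\beta$ are given those of $V$, $V(-1)$ and $\Q(-2)$. So the theorem also describes $\gr^WH^\bullet(\Cn(X))$ as an algebra of Hodge structures.

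\begin{example}
For $g=1$ we have $\cH=\Omega$. For $n\ge2$ the ideal $J_n$ is generated by $S^{\lceil n/2\rceil}V$ and $(\beta+3\lambda)S^{\lfloor n/2\rfloor-1}V$. This is the main theorem of \cite{Pag}. (The second exponent is printed there as $\lfloor n/2\rfloor$; the Hodge polynomial in the same paper agrees with $\lfloor n/2\rfloor-1$.)

For $g=2$ and $n=4$, the relations of degree four are $8\omega v+17\lambda\bar v+3\beta\bar v$, for $v\in V$. The Betti numbers are $1,4,6,16,24,6$.
\end{example}

\begin{cor}\label{cor:gen}
For $g\ge2$ and $n\ge3$, a minimal space of generators of $H^\bullet(\Cn(X))$ is
\[
\Q\beta\ \oplus\bigoplus_{2l+1\le n}W_{1,l}\ \oplus\bigoplus_{g+2l+1<n}\iota W_{g,l}.
\]
The summands have degrees $3$, $2l+1$ and $g+2l+1$ respectively.
\end{cor}
\begin{proof}
A closed form of positive degree is exact. It is thus a sum of products $\partial f\,\bar v_1\cdots\bar v_i$ with $f\in S^{l+1}V$, and $\partial S^{l+1}V=W_{1,l}$.

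For $w=x_1^l\bar x_1\cdots\bar x_k$, the forms of Corollary~\ref{cor:bases}(2) lie in the $\ext V$-module generated by the forms $f(x_1,\dots,x_g)\,\bar x_1\cdots\bar x_g$. The latter belong to $W=\bigoplus_lW_{g,l}$, as one sees by acting with $\mathrm{GL}_g\subset\Sp(V)$. Hence every closed form killed by $\omega$ lies in $\ext V\cdot W=\partial(\ext V\cdot\iota W)$. So every $D$-cocycle of $\Omega$ is a closed form plus an element of $\ext V\cdot\iota W$. This shows that the $W_{1,l}$ and the $\iota W_{g,l}$ generate $\cH$.

By Corollary~\ref{cor:bases}(1), the only $0$-forms in $\cH$ are the constants, and its $i$-forms are closed for $i<g-1$. So a decomposable $1$-form is zero and a decomposable $(g-1)$-form is closed. Hence these generators of $\cH$ are minimal. The other basis elements of positive degree are decomposable, since they differ from the generators in isomorphism type or in form degree. Modulo decomposables, $J_n$ then kills exactly the $W_{1,l}$ of degree greater than $n$ and the $\iota W_{g,l}$ of degree at least $n$.
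\end{proof}

\section{Open and non-orientable surfaces}\label{s:other}
The space $\Cn(S^2)$ has the cohomology of $S^2$, of a point, or of $S^3$, for $n=1$, $n=2$, or $n\ge3$ respectively (see \cite{Sal,DCK}). We now treat all the remaining surfaces.

\subsection{Open orientable surfaces}
Let $X^\circ=X\setminus\{q_0,\dots,q_b\}$, where now $g\ge0$ and $b\ge0$. Put $V'=V\oplus\langle u_1,\dots,u_b\rangle$ and $\Omega'=\ext V'\otimes SV'$. Give $\Omega'[s]$ the differential $ds=-\omega$, $d\Omega'=0$. Its cohomology ring is
\[R=\Omega'/(\omega)\oplus s\Ann(\omega).\]
Let $\sigma$ be the odd derivation of $\Omega'$ with
\[\sigma\bar h=2h\quad(h\in V'),\qquad\sigma v=0\quad(v\in V),\qquad\sigma u_a=\bar u_au_a.\]

\begin{thm}\label{thm:open}
The ring $H^\bullet(\Cn(X^\circ))$ is the quotient of $R$ by the span of all elements of degree greater than $n$ and of the elements $s\phi-\sigma\phi$, where $\phi\in\Omega'_{n-1}$ and $\omega\phi=0$.
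\end{thm}
\begin{proof}
Apply the Orlik--Solomon model \cite{Dup} to the divisors $z_i=z_j$ and $z_i=q_a$ of $X^n$. This gives an equivariant model $\tilde A$ of the ordered configuration space of $X^\circ$. It is obtained from $A$ by adjoining elements $u_a^{(i)}$ of degree one, for $0\le a\le b$, with $du_a^{(i)}=p^{(i)}$ and
\[
u_a^{(i)}u_c^{(i)}=0,\qquad u_a^{(i)}h^{(i)}=0\quad(\deg h>0),\qquad G_{ij}(u_a^{(i)}-u_a^{(j)})=u_a^{(j)}u_a^{(i)}.
\]
Following an idea of \cite{BMP} (see also \cite{Hua}), let $A^\circ$ be the quotient by all $p^{(i)}$ and $u_0^{(i)}$. Filter both algebras by the number of factors $G_{ij}$. The no-broken-circuit bases show that the associated graded algebras have the same description as $A$. The labels are now in $B=H^\bullet(X)\oplus\langle u_0,\dots,u_b\rangle$ and in $B/(p,u_0)=\Q\oplus V'$ respectively, and the graded differentials act only on the labels. Since $B\to\Q\oplus V'$ is a quasi-isomorphism, so is $\tilde A\to A^\circ$.

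Define $\pi,\nu\colon\Omega'[s]\to(A^\circ)^{\Sn}$ by the formulas of Section~\ref{s:model}. Then $\pi$ is a dga map. The map $\nu$ is bijective in length at most $n$, since this holds on the associated graded. We claim that
\[\pi(\phi)=\nu(\phi),\qquad\pi(s\phi)=\nu(s\phi+\sigma\phi)\qquad(\phi\in\Omega').\]

A monomial of $A^\circ$ vanishes if its degree exceeds the number of its indices. So the only possible coincidence is a single one, between $s$ and one factor of $\phi$. A factor $\bar h$ gives $2h$. A polynomial factor gives terms with three indices, which we may compute with $n=3$. For $v\in V$ we have $\pi(s)\pi(v)=(\sum G_{ij})^2v^{(1)}=0$. For $u=u_a$ put $G'_{ij}=G_{ij}-\frac12(u^{(i)}+u^{(j)})$. Then $G'_{ij}(u^{(i)}-u^{(j)})=0$ and $\pi(u)=\sum_{i<j}G'_{ij}u^{(i)}$. Hence $\pi(s-\bar u)\pi(u)=(\sum G'_{ij})^2u^{(1)}=0$, so the factor $u$ gives $\bar uu$. This proves the claim.

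It follows that $\ker\pi$ consists of $(s-\sigma)\Omega'_{n-1}$ and of everything above degree $n$. It is complementary to the subcomplex of length at most $n$. Since $d(s\phi-\sigma\phi)=-\omega\phi$, the theorem follows.
\end{proof}

\subsection{Non-orientable surfaces}\label{ss:nonor}
Let $\Sigma$ be non-orientable, with rational orientation sheaf $\mathfrak o$. In this case we put $V=H^1(\Sigma)$ and
\[\Omega''=\ext V\otimes S\,H^1(\Sigma;\mathfrak o),\]
again with generators of degrees one and two. If $\Sigma$ is closed, then $H^1(\Sigma;\mathfrak o)=V^*$ and $\Omega''$ is an algebra of polynomial polyvector fields. It carries the divergence $\dv=\sum_k\frac{\partial}{\partial\bar v_k}\frac{\partial}{\partial v_k^*}$, of degree $-3$, where $v_k$ and $v_k^*$ are dual bases.

\begin{thm}\label{thm:nonor}
If $\Sigma$ is open, $H^\bullet(\Cn(\Sigma))$ is the quotient of $\Omega''$ by all elements of degree greater than $n$. If $\Sigma$ is closed, it is $\Omega''[t]/J$, where $\deg t=3$ and $J$ is spanned by all elements of degree greater than $n+1$ and by
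\[\phi-t\dv\phi,\qquad\phi\in\Omega''_{n+1}.\]
\end{thm}
\begin{proof}
Write $H=H^\bullet(\Cn(\Sigma))$. Totaro's computation of the second page of the Leray spectral sequence \cite{Tot} is local on $\Sigma$. It applies here if a block of size $j$ is labelled by $H^\bullet(\Sigma;\mathfrak o^{\otimes(j-1)})$. As before, only blocks of size one and two contribute to the invariants. Define $\pi$ and $\nu$ as before, where $t$ is a pair labelled by a generator of $H^2(\Sigma;\mathfrak o)$, and $t=0$ if $\Sigma$ is open.

Since $H^2(\Sigma)=0$, the only coincidence that contributes is a factor $\bar v$ falling on a pair, which produces $t$. As $t^2=0$, a suitable normalization of $t$ gives
\[\pi(\phi)=\nu(\phi+t\dv\phi),\qquad\pi(t\phi)=\nu(t\phi).\]
So the invariant second page is the ring in the statement. Its generators lie in rows $0$ and $1$. Those in row $1$ are sums of pullbacks from the case $n=2$, where their differentials land in $H^{\ge3}(\Sigma^2)=0$. Hence the ring in the statement is $\gr H$. In the open case, any lifts of the generators finish the proof.

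Let $\Sigma$ be closed, with mapping class group $\Gamma$, and put $e=\dim V$. Every automorphism of $H_1(\Sigma;\Z)$ that preserves the intersection form modulo $2$ comes from $\Gamma$ \cite{GP}. So the image of $\Gamma$ has finite index in $\mathrm{GL}_e(\Z)$. For $e\geq1$ it contains the exchange of two crosscaps, of determinant $-1$. Its Zariski closure is therefore $L=\{\det=\pm1\}\subset\mathrm{GL}(V)$.

Let $\mathcal G$ be the Zariski closure of the image of $\Gamma$ in the group of filtered ring automorphisms of $H$. It acts on $\gr H$ through $L$, so the surjection $\mathcal G\to L$ has unipotent kernel. By the Levi decomposition \cite{Mos}, this surjection has a section. Thus $L$ acts on the filtered ring $H$, and we lift the generators to an $L$-equivariant surjection $\tilde\pi\colon\Omega''[t]\to H$.

Let $\phi\in\ext^iV\otimes S^lV^*$ have degree $n+1$. The element $\tilde\pi(\phi-t\dv\phi)$ lies in a step of the filtration whose graded pieces are
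\[t\cdot\ext^{i+2j-1}V\otimes S^{l-j-1}V^*,\qquad j\ge1.\]
We show that none of these has a constituent in common with $\ext^iV\otimes S^lV^*$. For odd $j$, the element $-1\in L$ acts with opposite signs. For even $j$, the piece is zero unless $e\ge3$. By the Pieri rule, the first and last entries of a highest weight of $\ext^iV\otimes S^lV^*$ differ by $l-1$, $l$ or $l+1$. For the piece above, this difference is at most $l-j\le l-2$. Hence $\tilde\pi(J)=0$, and a dimension count concludes the proof.
\end{proof}

\section{Formality}\label{s:formal}

\begin{lemma}\label{lem:formal}
Let $B$ be a dga whose cohomology $H$ is connected and vanishes above degree $c\geq1$. Suppose that a Sullivan algebra $P$ has maps to $B$ and to $(H,0)$ that induce isomorphisms in degrees at most $c$. Then $B$ is formal.
\end{lemma}
\begin{proof}
Extend $P\to B$ to a Sullivan model by adding generators of degree at least $c$, and send these to zero in $H$. Their differentials have degree greater than $c$, so this defines a dga map to $(H,0)$. It is a quasi-isomorphism.
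\end{proof}

\begin{thm}\label{thm:formal}
Let $\Sigma$ be a connected surface of finite type. The space $\Cn(\Sigma)$ fails to be formal over $\Q$ exactly in the following two cases:
\begin{enumerate}
\item $\Sigma$ is closed and orientable of genus $g\ge2$, and $n\ge3$;
\item $\Sigma$ is open and orientable of genus $g\ge1$, and $n\ge g+1$.
\end{enumerate}
\end{thm}
\begin{proof}
Write $H=H^\bullet(\Cn(\Sigma))$. If $\Cn(\Sigma)$ is formal, then any map from a Sullivan algebra to its model yields a dga map $\psi$ to $(H,0)$ with the same effect on cohomology.

\emph{Closed orientable surfaces.} For the sphere and for $n=1$ formality is clear, and for the torus it is proved in \cite{Pag}. Let $g\ge2$. For $n=2$, Theorem~\ref{thm:main} gives $H=\ext V/\ext^{\ge3}V$, and Lemma~\ref{lem:formal} applies with $P=\ext V$. For $n\ge3$, formality would give $\psi\colon M\to H$ with $[x_1\bar x_1]=\psi(x_1)\psi(\bar x_1)$. But $x_1\bar x_1\in W_{1,1}$ is indecomposable by Corollary~\ref{cor:gen}.

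\emph{Open orientable surfaces.} For $g=0$ the model $A^\circ$ has zero differential. The ideal $\Ann(\omega)$ starts in degree $g$. So for $n\le g$, Lemma~\ref{lem:formal} applies with $P=\Omega'[s]$, $c=n$ and $s\mapsto0\in H$.

Let $n>g\ge1$ and $\phi=\bar x_1\cdots\bar x_g$. Formality would give $[s\phi]=\psi(s)[\phi]=[\bar h\phi]$ for some $h\in V'$. By Theorem~\ref{thm:open} this forces $n=g+1$ and $2\iota\phi-\bar h\phi\in(\omega)$. Taking the part of polynomial degree one, we get $\iota\phi\in(\omega)$. This is false, since $\iota\phi$ is nonzero and involves no $\bar y_k$.

\emph{Non-orientable surfaces.} If $\Sigma$ is open or $n=1$, apply Lemma~\ref{lem:formal} with $P=(\Omega'',0)$ and $c=n$. Let $\Sigma$ be closed and $n\ge2$, and keep the notation of Section~\ref{ss:nonor}. We use obstruction theory in the manner of \cite{HS}.

Adjoin to $P_{-1}=(\Omega''[t],0)$ spaces of generators $Y_0,Y_1,\dots$ of degree $n$, as follows. The differential maps $Y_0$ isomorphically onto the part of $J$ of degree $n+1$, and $Y_k$ isomorphically onto the cocycles in $V\otimes Y_{k-1}$. Put $P_k=P_{k-1}[Y_k]$ and $P=\bigcup P_k$. The map $P\to H$ that extends $\tilde\pi$ by zero induces isomorphisms in degrees at most $n+1$. Let $B$ be the algebra of Sullivan forms of $\Cn(\Sigma)$, and let $f\colon P_{-1}\to B$ represent $\tilde\pi$. By Lemma~\ref{lem:formal}, it suffices to extend $f$ to $P$.

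We first show that
\begin{equation}\label{eq:hom}
\Hom_L(Y_k,H^{n+1})=0\qquad(k\ge1).
\end{equation}
Let $\delta\colon S^kV\otimes\Omega''\to S^{k-1}V\otimes\Omega''$ be the Koszul differential. By construction, $Y_k$ is the space of $\phi\in S^kV\otimes\Omega''_{n+1}$ with $\delta\phi=\delta\dv\phi=0$. Such a $\phi$ is killed by $\delta\dv+\dv\delta$, which is the contraction between $S^kV$ and $SV^*$. For $e\le1$ this gives $Y_k=0$.

For $e\ge2$, the kernel of the contraction on $S^kV\otimes S^lV^*$ is irreducible. So the highest weights of $Y_k$ and of $H^{n+1}\cong\Omega''_{n-2}$ have the forms
\[(k,0,\dots,0,-l)+\eta\qquad\text{and}\qquad(0,\dots,0,-l')+\eta',\]
where $\eta,\eta'\in\{0,1\}^e$ have sums $n+1-2l$ and $n-2-2l'$. Two such modules are isomorphic over $L$ only if the first weight minus the second is $(2c,\dots,2c)$ for an integer $c$. The first entries show that $c\ge0$.
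\begin{itemize}
\item If $c=0$, the first entries give $k=1$, while the sums of the entries give $k\equiv0\pmod3$.
\item If $c>0$ and $e\ge3$, the second entries cannot differ by $2c$.
\item If $c>0$ and $e=2$, the last entries give $l'>l$, while $2l'\le n-2<2l$.
\end{itemize}
This proves \eqref{eq:hom}.

The map $f$ extends to $P_0$. Suppose that it extends to $P_{k-1}$. Each extension $f'$ has an obstruction $[f'd]\in\Hom(Y_k,H^{n+1})$, which vanishes exactly when $f'$ extends to $P_k$. Since $dY_j\subset V\otimes Y_{j-1}$ for $j\geq1$, these obstructions form an affine subspace $O$. By the homotopy extension property, $O$ depends only on the homotopy class of $f$, that is, only on $\tilde\pi$.

The action of $\mathcal G$ on $H$ lifts uniquely to the free algebra $P_{-1}$ (with $t$ fixed if $n=2$), and then to $P$. By naturality $O$ is stable under $\Gamma$, hence under $\mathcal G$ and $L$. As $L$ is reductive, $O$ contains a fixed point, which is $0$ by \eqref{eq:hom}. So $f$ extends to $P_k$, and by induction this holds for all $k$.

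Finally, the extensions of $f$ to $P_k$ form an affine space that is finite-dimensional modulo homotopy relative to $P_{-1}$. Those that extend to $P_{k'}$ form nonempty affine subspaces, closed under such homotopies, and these stabilize as $k'$ grows. By the Mittag-Leffler argument, $f$ extends to $P$.
\end{proof}

\section{The action of the mapping class group}\label{s:mcg}
Let $X$ again be closed and orientable, with mapping class group $\Gamma$, and write $f_V\in\Sp(V)$ for the action of $f\in\Gamma$ on $V$. For $g\ge3$ the Johnson homomorphism identifies the rational abelianization of the Torelli group with $W_{3,0}$, and with $\ext^3V$ for the surface with one boundary component \cite{Joh}. It extends to a crossed homomorphism $T_0\colon\Gamma\to W_{3,0}$ \cite{Mori}. For $g=2$ we put $T_0=0$.

For $T\in\ext^3V$, let $v\lrcorner T$ be its contraction with $\langle v,\cdot\rangle$. Let $e_T$ be the automorphism of $M$ given by
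\[\bar v\mapsto\bar v,\qquad v\mapsto v+v\lrcorner T,\qquad\beta\mapsto\beta+\tfrac32T.\]

\begin{thm}
Let $g\ge2$ and $n\ge3$. The isomorphism $\cH[\beta]/J_n\cong H^\bullet(\Cn(X))$ can be chosen so that each $f\in\Gamma$ acts as $e_{cT_0(f)}\circ f_V$, for a constant $c\neq0$.
\end{thm}
\begin{proof}
The group $\Gamma$ preserves the Leray filtration and acts on the associated graded through $f_V$. For $(g,n)=(2,3)$ the generators lie in degrees one and three, where the filtration has a single step, and we are done.

In the other cases $J_n$ vanishes up to degree three, so $(\Omega,D)$ is a $2$-minimal model of $\Cn(X)$. By the uniqueness of such models \cite[\S5]{Morg}, the action of $f$ on the image of $\cH$ is induced by an automorphism of $(\Omega,D)$. After composition with $f_V^{-1}$, this automorphism fixes $\bar v$ and changes $v$ by a cocycle, that is, by an element of $\ext^2V$. The filtration shows that $f$ changes $\beta$ by a class from $\ext^3V$. So $ff_V^{-1}$ acts as an element of the vector group $\Hom(V,\ext^2V)\oplus\ext^3V$ of automorphisms of $M$.

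Let $U$ be the stabilizer of $J_n$ in this vector group, modulo the elements that act trivially on $\cH[\beta]/J_n$. It is an $\Sp(V)$-module on which $-1$ acts by $-1$, and $f\mapsto ff_V^{-1}$ is a crossed homomorphism $\Gamma\to U$. Changing it by a coboundary amounts to changing our isomorphism by an element of $U$. For $g=2$ the central hyperelliptic involution gives $H^1(\Gamma;U)=0$, and we are done.

For $g\ge3$ the central element $-1$ gives $H^\bullet(\Sp_{2g}(\Z);U)=0$, so $H^1(\Gamma;U)=\Hom_{\Sp}(W_{3,0},U)$. By Lemma~\ref{lem:dec}, $W_{3,0}$ occurs once in $\Hom(V,\ext^2V)$ and once in $\ext^3V$. We may thus assume that $ff_V^{-1}$ acts by
\[v\mapsto v+c\,v\lrcorner T_0(f),\qquad\beta\mapsto\beta+c'T_0(f).\]

To find the constants, restrict to $X^\circ=X\setminus\{q_0\}$, for which $A^\circ$ is the second page of the Leray spectral sequence. On associated graded rings, restriction is induced by $p,t\mapsto0$. It sends $x_1\bar x_1$ to $x_1\bar x_1$ and $\beta$ to $\lambda$, and it is injective on $W_{3,0}$ by Theorem~\ref{thm:open}.

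Take a Torelli class $f$ fixing a disc around $q_0$, whose Johnson invariant $T$ is a nonzero multiple of $\bar y_1\bar x_2\bar x_3$. Then $f-1$ induces a derivation of $\gr H^\bullet(\Cn(X^\circ))$ that kills every $\bar v$. By Johnson's theorem and Schur's lemma, it sends $v$ to $c''v\lrcorner T$ for some constant $c''$, and therefore $\lambda$ to $\frac32c''T$. Evaluating on $x_1\bar x_1$ and on $\beta$, we get $c=c''$ and $c'=\frac32c''$.

Suppose that $c''=0$. Then $f$ acts trivially on $H^{\le2}(\Cn(X^\circ))$. Adding points near the puncture is injective on homology, so $f$ acts trivially on $H^\bullet(\mathcal C^2(X^\circ))$, which vanishes above degree two. By \cite[Theorem A]{BS}, the kernel of this action is the kernel of the Johnson homomorphism. This contradicts $T\ne0$.
\end{proof}

\end{document}
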